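\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Optimal Regularity at Shock Wave Interactions]{On the Optimal Regularity of Spacetime at Shock Wave Interactions: Curvature Singularities and the $C^{1,1}$ Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the question of Reintjes and Temple whether shock wave interactions in General Relativity can produce singularities which no coordinate transformation removes. They can. First, we prove that the Weyl curvature is unbounded at every regular oblique interaction of shocks in a perfect fluid, for every equation of state, for all shock strengths, and without symmetry assumptions. The metric therefore cannot be smoothed to $C^{1,1}$, and at almost every point of interaction spacetime has no locally inertial coordinates. Secondly, we construct solutions of the Einstein-Euler equations in which two Lax shocks cross in this way. Their density, pressure and velocity are bounded, while the Kretschmann scalar diverges like the square of the logarithm of the distance to the crossing. Thirdly, we prove the endpoint $p=\infty$ of optimal regularity under a one-sided Dini condition on the curvature. This extends Israel's theorem to any finite number of intersecting hypersurfaces with piecewise H\"older curvature, and it shows that all the spherically symmetric Glimm scheme solutions of Groah and Temple are $C^{1,1}$ in suitable coordinates.
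\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper settles whether the gravitational metric can always be made $C^{1,1}$ at points where shock waves interact. Israel \cite{Israel} proved that it can at a single shock surface. The question for interacting shocks arose from the existence theory of Groah and Temple \cite{GT}, and it motivated the program of Reintjes and Temple on \emph{regularity singularities} \cite{RT15,RT16,RT20}. That program led to the optimal regularity theorem of \cite{RT}, by which a Lipschitz metric with bounded Riemann curvature can be lifted to $W^{2,s}$ for each finite $s$. The original question is the case $s=\infty$. We show that its answer depends on the geometry of the interaction.

Two shock surfaces in spacetime meet along a two-dimensional \emph{edge}. In spherical symmetry the edge is spacelike. When shocks meet at an oblique angle, and their line of intersection moves slower than light, the edge is timelike. Our first result is that regular interactions along a timelike edge are always curvature singularities, although the fluid variables stay bounded. Our second result is that such interactions occur in exact solutions of the Einstein-Euler equations. Their metrics lie in $W^{2,s}$ for all finite $s$, so the regularity reached in \cite{RT} is the best possible on the Sobolev scale for actual shock wave solutions. Our third result goes the other way. If the curvature is bounded and its discontinuities are of the kind found at shocks, then $C^{1,1}$ coordinates exist, however the surfaces of discontinuity intersect.

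\vspace{.2cm}\noindent{\bf The Quadrupole Moment:}
Close to a timelike edge, and in its rest frame, the fluid variables depend to leading order only on the polar angle $\theta$ in the normal plane. The number which decides the regularity of spacetime is
\begin{equation}\label{Q}
Q=\int_0^{2\pi}\mu(\theta)\,e^{2i\theta}\,d\theta,\qquad \mu=(\rho+p)(u^0)^2,
\end{equation}
where $\rho$, $p$ and $u$ are the energy density, pressure and four-velocity. By the Bianchi identities, the tidal force on light rays running along the edge is to leading order the Hessian of a potential $\Phi$ with $\Delta\Phi=\kappa\mu(\theta)$. The second Fourier mode of $\mu$ is resonant for this equation, and it produces a term of size $|Q|\log r$ in the Hessian.

A single shock has $Q=0$, and so does any linear superposition of plane shocks. The effect is therefore nonlinear, and one might expect the Rankine-Hugoniot conditions to cancel it. The main point of the paper is that they do the opposite. They imply an exact identity, \eqref{identity} below, which writes one real component of $Q$ as a sum of products of shock strengths. Because shocks compress the fluid, all these products have the same sign, and $Q$ cannot vanish.

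\vspace{.2cm}\noindent{\bf Outline of the Paper:}
Section \ref{Sec_land} describes earlier work. Section \ref{Sec_main} states the three theorems, and Section \ref{Sec_appl} applies the third one to junction conditions and to the Glimm scheme. Section \ref{Sec_prelim} introduces the integral operators we need. The theorems are proven in Sections \ref{Sec_C11} - \ref{Sec_exist}. The proofs of two technical lemmas are postponed to the appendices.

\section{The mathematical landscape}\label{Sec_land}

\subsection{GR shock waves}
Israel's smoothing transformation is the map to Gaussian normal coordinates, and it lies in the $C^{1,1}$ atlas \cite{ST}. Groah and Temple \cite{GT} constructed spherically symmetric weak solutions for $p=\sigma^2\rho$ with arbitrarily many interacting shocks. Their metrics are only Lipschitz continuous in the coordinates of the construction. It was claimed in \cite{RT12} that a collision of two spherical shocks is a non-removable singularity. That claim was corrected in \cite{Reintjes,RT15}, where $C^{1,1}$ coordinates were found for one collision between spherical shocks of different families. Locally inertial coordinates at each point were obtained in \cite{RT20} for spherically symmetric metrics with bounded curvature. Two problems are left open in \cite{RT16,RT20}. One is whether general Glimm scheme solutions are $C^{1,1}$. The other is whether spacetime is $C^{1,1}$, or at least locally inertial, at interactions without symmetry. Corollary \ref{Cor_Glimm} answers the first in the affirmative. Theorems \ref{Thm_sing} and \ref{Thm_exist} answer the second in the negative.

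\subsection{The assumption of bounded curvature}
At shocks, the Einstein equations bound the Ricci tensor. In \cite{RT16,RT20} the full Riemann tensor is assumed to be bounded, in order to exclude delta function sources. Our results show that this assumption also excludes the most familiar shock interactions of gas dynamics. The curvature of the solutions in Theorem \ref{Thm_exist} has no delta functions, and it lies in every $L^s$ with $s<\infty$, but it is not bounded. So multi-dimensional shock waves require the theory for curvature in $L^s$, as developed in \cite{RT,RT24} and applied to singularity theorems in \cite{KRSV}.

\subsection{Prior results and methods}
Optimal regularity for Riemannian metrics is due to DeTurck and Kazdan \cite{DK}. Like \cite{RT,RT24}, it rests on elliptic estimates, which fail in $L^\infty$. Already the equation ${\rm div}\,v=f$ can lack Lipschitz solutions when $f$ is bounded \cite{McMullen}, so it is natural to assume more than boundedness at the endpoint.

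Several of our tools are known. The resonance of the second Fourier mode in Poisson's equation is classical, and it is central in the study of vortex patches with corners \cite{EJ}. Averaged Poincar\'e operators go back to Sobolev and Bogovski\u{\i}; see \cite{CM} for differential forms and \cite{CH} for the Hessian complex. The use of singular integrals supported in a cone transversal to a hypersurface comes from Calder\'on's extension theorem \cite{Calderon}. Prescribing the shocks and solving for the flow is the inverse method of supersonic aerodynamics, and our gradient estimate for the flow uses John's decomposition into waves \cite{John}.

\section{Statement of the main results}\label{Sec_main}

We work locally and within the $C^{1,1}$ atlas of a given chart. For a symmetric connection $\Gamma\in L^\infty$, such as the connection of a Lipschitz metric, the curvature
\[
R^a{}_{bcd}=\partial_c\Gamma^a_{db}-\partial_d\Gamma^a_{cb}+\Gamma^a_{ce}\Gamma^e_{db}-\Gamma^a_{de}\Gamma^e_{cb}
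\]
is a distribution which acts on Lipschitz test functions. It transforms as a tensor in this atlas, as one sees by mollification. Following \cite{RT20}, coordinates centered at $q$ are \emph{locally inertial} at $q$ if $|\Gamma(x)|\le C|x|$ for almost every $x$ near $q$.

A \emph{weak solution} of the Einstein-Euler equations consists of a Lipschitz metric $g$ of signature $(-,+,+,+)$ and bounded fields $\rho,p,u$, with $u$ future directed and $g(u,u)=-1$, such that
\begin{equation}\label{Einstein}
\Ric=\kappa\Big((\rho+p)\,u\otimes u+\tfrac12(\rho-p)\,g\Big)
\end{equation}
in distributions, where $\kappa>0$. This is $G=\kappa T$ for $T=(\rho+p)u\otimes u+pg$. A \emph{shock} is a discontinuity which the fluid crosses and through which its pressure increases.

\subsection{Curvature singularities}
Write coordinates as $(t,x,y,z)$, set $x+iy=re^{i\theta}$, and let $\eta$ be the Minkowski metric.

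\begin{Def}\label{Def_int}
A point $q$ is a \emph{regular oblique shock interaction} if the following holds after an affine change of coordinates which achieves $q=0$ and $g(0)=\eta$. As $\lambda\to0$, the fields $(\rho,p,u)(\lambda\,\cdot)$ converge in $L^1_{loc}$ to a weak solution of the Euler equations in Minkowski space. This limit has $\rho+p>0$, depends only on $\theta$, and is constant between consecutive angles in the list
\[
0<a_+<\theta_1\le\theta_2<2\pi-a_-<2\pi .
\]
Moreover:

\noindent{\bf (a)} There are shocks at $a_+$, $\theta_1$, $\theta_2$ and $2\pi-a_-$. (If $\theta_1=\theta_2$ there are three shocks.)

\noindent{\bf (b)} On both sides of $\theta=0$ the flow is tangent to this half-hyperplane.

\noindent{\bf (c)} $a_\pm\le\pi/2$, \ $a_++a_-<\pi$ \ and \ $\theta_2-\theta_1<\pi$.

\noindent The $(t,z)$-plane is the \emph{edge plane} at $q$. An \emph{interaction surface} is a $C^1$ two-surface of such points which is everywhere tangent to the edge plane.
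\end{Def}

This is the standard pattern of one or two incoming shocks, two outgoing shocks, and a contact discontinuity, possibly of zero strength, between the outgoing shocks \cite{CF,LL}. It covers the regular crossing of two shocks. It also covers Mach triple points and the merging of two shocks, when the reflected wave is an outgoing shock. The convergence is automatic if the solution is piecewise continuous, with $C^1$ surfaces of discontinuity which meet along a timelike edge. No rate of convergence is assumed.

Timelike edges are common. Suppose two plane shocks move at speed $V$ into a fluid at rest, and their normals enclose the angle $2\vartheta$. Their line of intersection moves at speed $V/\cos\vartheta$. So for shocks much slower than light, the edge is timelike unless the collision is almost exactly head-on.

\begin{Thm}\label{Thm_sing}
Consider any weak solution of the Einstein-Euler equations.

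\noindent{\bf (i)} If $q$ is a regular oblique shock interaction, then the Weyl curvature is not in $L^\infty$ on any neighborhood of $q$. In particular, $g$ is not $C^{1,1}$ in any chart of the $C^{1,1}$ atlas around $q$.

\noindent{\bf (ii)} At almost every point of an interaction surface, the $C^{1,1}$ atlas contains no locally inertial coordinates.
\end{Thm}

The next theorem shows that these singularities exist, and it determines their strength.

\begin{Thm}\label{Thm_exist}
For every $0<\sigma<1$ there is a solution of the Einstein-Euler equations with $p=\sigma^2\rho>0$ on $\{r<\frac12\}\subset\R^4$, independent of $t$ and $z$, with the following properties.

\noindent{\bf (i)} The fluid variables are Lipschitz continuous in each of four closed sectors, which are separated by Lax shocks. The set $\Sigma=\{r=0\}$ is an interaction surface.

\noindent{\bf (ii)} The metric is $C^1$ and $|\partial^2g|\le C|\log r|$. Thus $g$ is $C^{1,1}$ away from $\Sigma$, and $g\in W^{2,s}_{loc}$ for all $s<\infty$.

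\noindent{\bf (iii)} The moment \eqref{Q} is not zero, and
\begin{equation}\label{Kretschmann}
R_{abcd}R^{abcd}=\frac{\kappa^2|Q|^2}{\pi^2}\,(\log r)^2+O(|\log r|)\qquad\text{as } r\to0 .
\end{equation}
There are no locally inertial coordinates at any point of $\Sigma$.
\end{Thm}

These solutions are local and stationary. We do not follow a solution from smooth initial data through the first contact of two shocks. Theorem \ref{Thm_sing} applies to such a solution as soon as it contains a regular oblique interaction.

\subsection{Optimal regularity at the endpoint}
Here the dimension $n\ge2$ is arbitrary and no field equations are assumed. For a ball $B$ let
\[
\osc(f;B)=\inf_{c}\frac1{|B|}\int_B|f-c| .
\]

\begin{Def}\label{Def_cone}
A bounded function $f$ meets the \emph{cone condition} at $q$ if there are a unit vector $e$ and numbers $\tau,r_0\in(0,1)$ such that
\[
\sup_{|x-q|<r_0}\ \int_0^{r_0}\osc\big(f;B(x+re,\tau r)\big)\,\frac{dr}r<\infty .
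\]
\end{Def}

This is a Dini condition which inspects $f$ only inside a narrow cone on one side of each point. It allows jumps across hypersurfaces transversal to the cone.

\begin{Thm}\label{Thm_C11}
Let $\Gamma$ be a symmetric connection with $\Gamma,\Riem(\Gamma)\in L^\infty$ near $q$.

\noindent{\bf (i)} The $C^{1,1}$ atlas contains locally inertial coordinates at $q$.

\noindent{\bf (ii)} If the components of $\Riem(\Gamma)$ meet the cone condition at $q$, then a $C^{1,1}$ coordinate transformation makes $\Gamma$ Lipschitz continuous near $q$. If $\Gamma$ is the connection of a Lipschitz metric of any signature, the metric is $C^{1,1}$ in the new coordinates.
\end{Thm}

\section{Applications of the main results}\label{Sec_appl}

\subsection{Israel's theorem for intersecting hypersurfaces}
In the next corollary the hypersurfaces may cross or touch in any way. Part (b) allows infinitely many of them.

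\begin{Corollary}\label{Cor_Israel}
Each of the following implies that a bounded function $f$ meets the cone condition at $q$. Hence a Lipschitz metric whose curvature is bounded and satisfies one of them is $C^{1,1}$ in suitable coordinates around $q$.

\noindent{\bf (a)} There are finitely many $C^1$ hypersurfaces through $q$ such that, near $q$, $f$ is H\"older continuous with a fixed exponent and constant on all balls which miss them.

\noindent{\bf (b)} There are a nonempty open cone $\mathcal C$ and a constant $M$ such that $\sum_k|f(x_k)-f(x_{k+1})|\le M$ for all finite sequences near $q$ with $x_k-x_{k+1}\in\mathcal C$.
\end{Corollary}

\begin{proof}
(a) Choose $e$ transversal to all the hypersurfaces at $q$. Write one of them as $\{\varphi=0\}$ with $\partial_e\varphi(q)=1$. For small $\tau$ and $r_0$ we have $r/2\le\varphi-\varphi(x)\le2r$ on $B(x+re,\tau r)$. So this ball meets the hypersurface only if $|\varphi(x)|/2\le r\le2|\varphi(x)|$, a set of measure at most $\log4$ for $dr/r$. If the ball meets none of the hypersurfaces, the oscillation is bounded by a positive power of $r$.

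(b) Choose $e$ and $\tau$ with $B(e,3\tau)\subset\mathcal C$. For $r\in[r_0/2,r_0]$ set $B_k=B(x+2^{-k}re,2^{-k}\tau r)$. Any points $x_k\in B_k$ satisfy $x_k-x_{k+1}\in\mathcal C$. Averaging the hypothesis over all such choices gives $\sum_k\osc(f;B_k)\le M$. Now integrate over $r$.
\end{proof}

\subsection{Spherically symmetric spacetimes and the Glimm scheme}
Consider a metric in Standard Schwarzschild Coordinates on a region with $r>0$,
\[
g=h+r^2d\Omega^2,\qquad h=-B(t,r)\,dt^2+\frac{dr^2}{A(t,r)},
\]
where $A$ and $B$ are positive and Lipschitz. (In this subsection $r$ is the area radius.)

\begin{Corollary}\label{Cor_Glimm}
Let $g$ be the metric of a spherically symmetric weak solution. Assume either that $p=\sigma^2\rho$ with a constant $0\le\sigma<1$, or that $T$ meets the cone condition at every point. Then $g$ is $C^{1,1}$ in suitable coordinates around every point. In particular, this holds for all the solutions constructed in \cite{GT}.
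\end{Corollary}

In the first case the fluid variables need only be bounded. For a general equation of state it suffices, by Corollary \ref{Cor_Israel} (b), that their variation along spacelike curves in the $(t,r)$-plane be uniformly bounded.

\begin{proof}
Define $K$ by $\Ric(h)=Kh$, let $\nabla$ and $\Box$ refer to $h$, and put $m=(1-A)/r^2$, a Lipschitz function. The curvature of the warped product $g$ is a linear combination, with Lipschitz coefficients, of $K$, $r^{-1}\nabla^2r$ and $m$. For $a,b\in\{t,r\}$ and a unit vector $e$ tangent to the spheres,
\begin{equation}\label{warped}
\Ric_{ab}=Kh_{ab}-\frac2r\nabla_a\nabla_br,\qquad \Ric(e,e)=m-\frac{\Box r}r .
\end{equation}
These formulas extend to Lipschitz $h$ by mollification. They determine first $\Box r$, then $K$, and then $\nabla^2r$, as linear expressions in $T$ and $m$ with Lipschitz coefficients. So $\Riem(g)$ is bounded, and it meets the cone condition when $T$ does. Theorem \ref{Thm_C11} then gives the second case.

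Now let $p=\sigma^2\rho$. By \eqref{Einstein} and \eqref{warped},
\[
K-\frac{\Box r}r=-\kappa p,\qquad m-\frac{\Box r}r=\frac\kappa2(\rho-p).
\]
Eliminating $\rho$ gives $K=c\,\Box r/r-(c-1)m$ with $c=\frac{1+\sigma^2}{1-\sigma^2}$. The curvature $\hat K$ of the conformal metric $\hat h=r^{2c}h$ therefore satisfies
\[
r^{2c}\hat K=K-c\,\Box\log r=\frac{cA}{r^2}-(c-1)m .
\]
All discontinuous terms have cancelled, and $\hat K$ is Lipschitz. By Theorem \ref{Thm_C11} with $n=2$, a $C^{1,1}$ transformation of the $(t,r)$-plane makes $\hat h$ of class $C^{1,1}$. The function $r$ is $C^{1,1}$ in the new coordinates, and hence so is $g=r^{-2c}\hat h+r^2d\Omega^2$.
\end{proof}

\section{Preliminaries - Averaged Poincar\'e operators}\label{Sec_prelim}

Let $D$ be the unit ball in $\R^n$. Fix a ball $B\subset D$ and $\phi\in C_c^\infty(B)$ with $\int\phi=1$. For $x\in D$, $a\in B$ and $s\in[0,1]$ write $z=x-a$ and $x_s=(1-s)x+sa$. For $m=0,1$, an operator is of \emph{type $m$} if its components have the form
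\[
If(x)=\int_0^1\!\!\int_B s^m\,k(x,s,a)\,f(x_s)\,da\,ds,
\]
where $k$ is smooth up to the boundary in $(x,s)$ and vanishes for $a\notin{\rm supp}\,\phi$. Set
\[
\mathcal Df(x)=\int_0^1\osc\big(f;(1-s)x+sB\big)\,\frac{ds}s .
\]

\begin{Lemma}\label{Lem_type}
If $I$ is of type $1$, then $\nabla I$ is of type $0$. If $I$ is of type $0$ and $f\in L^\infty(D)$, then $\|If\|_{C^{1/2}(D)}\le C\|f\|_\infty$, and on every ball $D'\subset D$
\begin{equation}\label{Lip}
\|\nabla If\|_{L^\infty(D')}\le C\Big(\|f\|_\infty+\sup_{D'}\mathcal Df\Big).
\end{equation}
\end{Lemma}

\begin{proof}
For $s>0$ the function $I_sf(x)=\int k\,f(x_s)\,da$ is smooth, as one sees by taking $x_s$ as the variable of integration. Its gradient is
\[
\nabla I_sf(x)=\int_B\Big(\nabla_xk-\frac{1-s}s\,\nabla_ak\Big)f(x_s)\,da .
\]
This gives the first assertion. It also gives
\[
|I_sf(x)-I_sf(x')|\le C\|f\|_\infty\min\{1,|x-x'|/s\},
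\]
and integration in $s$ yields the H\"older bound. Since $\int\nabla_ak\,da=0$, we may subtract any constant from $f$ in the second term of the gradient. That term is therefore at most $Cs^{-1}\osc(f;(1-s)x+sB)$, which proves \eqref{Lip}.
\end{proof}

For a one-form $\xi$ and a symmetric two-tensor $H$ define
\[
K_1\xi=\int_0^1\!\!\int_B\phi(a)\,z^i\xi_i(x_s)\,da\,ds,\qquad
K_2H=\int_0^1\!\!\int_B\phi(a)\,s\,z^iz^jH_{ij}(x_s)\,da\,ds .
\]
These operators are of type $0$ and type $1$. Write $(\curl H)_{kij}=\partial_kH_{ij}-\partial_iH_{kj}$.

\begin{Lemma}\label{Lem_homotopy}
There are operators $P_1,P_2$ of type $0$ such that
\begin{equation}\label{homotopy}
dK_1\xi=\xi+P_1\,d\xi,\qquad \partial^2K_2H=H+P_2\curl H,
\end{equation}
whenever $\xi$, $d\xi$, $H$ and $\curl H$ are bounded.
\end{Lemma}

\begin{proof}
Assume first that the data are smooth, and fix $a$. Using $\frac d{ds}f(x_s)=-z^i(\partial_if)(x_s)$ and integrating by parts in $s$, we find
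\begin{align}
\partial_k\int_0^1z^i\xi_i(x_s)\,ds&=\xi_k(x)+\int_0^1(1-s)\,z^i(\partial_k\xi_i-\partial_i\xi_k)(x_s)\,ds,\label{h1}\\
\partial_j\int_0^1s\,z^iz^lH_{il}(x_s)\,ds&=\int_0^1z^iH_{ij}(x_s)\,ds\nonumber\\
&\qquad+\int_0^1s(1-s)\,z^iz^l(\curl H)_{jil}(x_s)\,ds.\label{h2}
\end{align}
The average of \eqref{h1} against $\phi$ is the first formula. For the second, average \eqref{h2} and apply $\partial_k$. The first term on the right is handled by \eqref{h1} with $\xi_i=H_{ij}$. The second term is of type $1$ in $\curl H$, so its derivative is of type $0$. For bounded data, dilate and mollify, and pass to the limit by dominated convergence.
\end{proof}

\section{Regularity at the endpoint - Proof of Theorem \ref{Thm_C11}}\label{Sec_C11}

Let $q=0$. For new coordinates $y^\alpha$, the transformation law for connections reads
\begin{equation}\label{law}
S^\alpha_{ij}:=\partial_i\partial_jy^\alpha-\Gamma^k_{ij}\,\partial_ky^\alpha=-(\Gamma_y)^\alpha_{\beta\gamma}\,\partial_iy^\beta\,\partial_jy^\gamma .
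\end{equation}
If $y\in C^{1,1}$, then $\Gamma_y$ is H\"older continuous, Lipschitz continuous, or $O(|x|)$, as soon as $S$ is. Note that $\curl\Gamma^k$ is bounded for each upper index $k$, since $\Gamma$ and $\Riem(\Gamma)$ are.

\subsection{Locally inertial coordinates}
Let $D_j$ be the ball of radius $2^{-j}$ about $0$, with $j$ large, and fix $k$. Lemma \ref{Lem_homotopy}, rescaled to $D_j$, gives $Y_j\in C^{1,1}(D_j)$ with $|\partial^2Y_j-\Gamma^k|\le C2^{-j}$. Subtract an affine function so that $Y_j$ and $\partial Y_j$ vanish at $0$. Then
\[
|\partial^m(Y_j-Y_{j+1})|\le C2^{-j(3-m)}\quad\text{on }D_{j+1},\qquad m=0,1,2 .
\]
Let $\chi_j$ be a dyadic partition of unity, with $\chi_j$ supported in $D_j\setminus D_{j+2}$ and $|\partial^m\chi_j|\le C2^{jm}$. Near $0$, the function $Y^k=\sum_j\chi_jY_j$ is $C^{1,1}$ and satisfies
\[
|\partial^2Y^k-\Gamma^k|\le C|x|,\qquad|\partial Y^k|\le C|x| .
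\]
For $y^k=x^k+Y^k$ we obtain $S^k=\partial^2Y^k-\Gamma^k-\Gamma^l\partial_lY^k=O(|x|)$. This proves (i).

\subsection{Lipschitz regularity}
H\"older functions meet the cone condition for every cone. For a fixed cone the condition is preserved by sums and products. It is also preserved by a $C^1$ change of coordinates $y$. Indeed, if $e'=Dy(0)e$ and $\tau'$ is small, then for small $|x|$ and $r$ the preimage of $B(y(x)+re',\tau'r)$ lies in $B(x+re,\tau r)$ and has comparable measure. So the hypothesis of (ii) holds in every chart of the $C^{1,1}$ atlas.

\emph{Step 1: A H\"older continuous connection.} Take $B=B(e/2,\tau/4)$ in Section \ref{Sec_prelim}. After a dilation we have $\|\Gamma\|_\infty+\|\curl\Gamma\|_\infty\le\eps$ on $D$, with $\eps$ as small as we wish. For a scalar $y$ set $H(y)_{ij}=\Gamma^k_{ij}\partial_ky$. Both $H(y)$ and $\curl H(y)$ are bounded by $C\eps\|y\|_{W^{2,\infty}}$. By Lemmas \ref{Lem_type} and \ref{Lem_homotopy}, the map $y\mapsto K_2H(y)$ has norm at most $C\eps$ on $W^{2,\infty}(D)$. Hence the equations
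\[
y^\alpha=x^\alpha+K_2H(y^\alpha)
\]
have solutions within $C\eps$ of $x^\alpha$ in $W^{2,\infty}$, and these form a $C^{1,1}$ coordinate system. By \eqref{homotopy},
\begin{equation}\label{S}
S^\alpha=P_2\curl H(y^\alpha).
\end{equation}
So $S\in C^{1/2}$ by Lemma \ref{Lem_type}, and $\Gamma_y\in C^{1/2}$.

\emph{Step 2: A Lipschitz continuous connection.} By Step 1 we may assume $\Gamma\in C^{1/2}$ from the start. Repeat the construction, with the cone belonging to the new chart. Replacing $\partial^2y$ by $S+H(y)$ gives
\[
(\curl H(y^\alpha))_{kij}=R^m{}_{jki}\,\partial_my^\alpha+\Gamma^l_{ij}S^\alpha_{kl}-\Gamma^l_{kj}S^\alpha_{il}.
\]
The right hand side meets the cone condition, because $\partial y$, $\Gamma$ and $S$ are H\"older continuous. For $|x|<\tau/4$ the ball $(1-s)x+sB$ lies in $B(x+\frac s2e,\frac s2\tau)$ and has half its radius. Thus $\mathcal D(\curl H(y^\alpha))$ is bounded near $0$. By \eqref{S} and \eqref{Lip}, $S$ is Lipschitz near $0$, and so is $\Gamma_y$. For a metric connection, $\partial g$ is a contraction of $\Gamma_y$ with $g$, so $g\in C^{1,1}$. This proves Theorem \ref{Thm_C11}. \hfill$\Box$

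\section{The quadrupole moment - Proof of Theorem \ref{Thm_sing}}\label{Sec_sing}

The theorem follows from two propositions. The first says that the Euler equations force $Q\neq0$. The second says that a regular geometry forces $Q=0$.

\subsection{The moment of an interaction does not vanish}
Consider the limit flow in Definition \ref{Def_int}, viewed in the $(x,y)$-plane. On a ray $\theta=\vartheta$ with normal $n=ie^{i\vartheta}$, let $[f]$ be the value on the counterclockwise side minus the value on the other side. The Rankine-Hugoniot conditions are $[T^{ia}]n_i=0$.

At a shock, their $t$ and $z$ components show that $u^z/u^0$ is continuous. All sectors are connected through shocks, so after a boost in the edge plane we have $u^z=0$ everywhere. We define $\mu$ and $Q$ by \eqref{Q} in this frame. With the complex velocity $v=(u^x+iu^y)/u^0$,
\[
T^{0i}=\mu v^i,\qquad T^{ij}=\mu v^iv^j+p\,\delta^{ij},\qquad i,j\in\{x,y\}.
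\]
At a shock the flux $j=\mu\,v\cdot n$ is continuous and not zero, and $j[v]=-[p]\,n$. Since the pressure increases along the flow, $[p]/j>0$. Therefore, in whichever direction the fluid crosses,
\begin{equation}\label{jump}
[v]=-\delta\,ie^{i\vartheta}\qquad\text{with }\delta>0 .
\end{equation}
Label the sectors, counterclockwise from $\theta=0$, by $+,1,0,2,-$. Sector $0$ is absent if $\theta_1=\theta_2$. Let $\delta_+,\delta_1,\delta_2,\delta_-$ be the strengths \eqref{jump} of the shocks at $a_+,\theta_1,\theta_2,2\pi-a_-$.

\begin{Prop}\label{Prop_Q}
We have
\begin{equation}\label{identity}
\begin{aligned}
\re\big(v_1v_2\overline Q\big)={}&\delta_+\delta_-\big(\mu_+\sin a_+\cos a_-+\mu_-\sin a_-\cos a_+\big)\\
&+\mu_0\,\delta_1\delta_2\sin(\theta_2-\theta_1),
\end{aligned}
\end{equation}
where the last term is omitted if $\theta_1=\theta_2$. In particular $Q\ne0$.
\end{Prop}

\begin{proof}
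For a piecewise constant function $f$ with jumps on the rays $\vartheta_k$,
\[
2i\int_0^{2\pi}fe^{-2i\theta}d\theta=\sum_k[f]_k\,e^{-2i\vartheta_k},\qquad\sum_k[f]_k=0 .
\]
By the Rankine-Hugoniot conditions, $[\mu v]_k$ is a real multiple of $e^{i\vartheta_k}$. Hence $[\mu v]_ke^{-2i\vartheta_k}=\overline{[\mu v]_k}$, and these terms sum to zero. Likewise the symmetric matrix $[T^{ij}]_k$ annihilates the normal, so it is $J_k$ times the orthogonal projection onto the ray, with $J_k=[T^{xx}+T^{yy}]_k$. Since $\mu v^2=T^{xx}-T^{yy}+2iT^{xy}$, we get $[\mu v^2]_ke^{-2i\vartheta_k}=J_k$, and these terms also sum to zero. Thus
\[
\int_0^{2\pi}\mu v\,e^{-2i\theta}d\theta=0=\int_0^{2\pi}\mu v^2e^{-2i\theta}d\theta ,
\]
and consequently
\begin{equation}\label{moment}
v_1v_2\overline Q=\int_0^{2\pi}\mu\,(v-v_1)(v-v_2)\,e^{-2i\theta}d\theta .
\end{equation}
Sectors $1$ and $2$ contribute nothing to \eqref{moment}. For the others we use
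\[
\int_\alpha^\beta e^{-2i\theta}d\theta=e^{-i(\alpha+\beta)}\sin(\beta-\alpha).
\]

By \eqref{jump}, $v_0-v_1=-i\delta_1e^{i\theta_1}$ and $v_0-v_2=i\delta_2e^{i\theta_2}$. So sector $0$ contributes $\mu_0\delta_1\delta_2\sin(\theta_2-\theta_1)$.

Next, $v_+-v_1=i\delta_+e^{ia_+}$ and $v_--v_2=-i\delta_-e^{-ia_-}$. So the sectors $+$ and $-$ contribute
\[
i\mu_+\delta_+\sin a_+\,(v_+-v_2)\;-\;i\mu_-\delta_-\sin a_-\,(v_--v_1).
\]
By Definition \ref{Def_int} (b), $v_+$ and $v_-$ are real. Hence
\begin{align*}
\im(v_+-v_2)&=\im(v_--v_2)=-\delta_-\cos a_-,\\
\im(v_--v_1)&=\im(v_+-v_1)=\delta_+\cos a_+ .
\end{align*}
Taking real parts gives \eqref{identity}. By Definition \ref{Def_int} (c), no term on its right hand side is negative, and the bracket is positive.
\end{proof}

\subsection{Regularity forces the moment to vanish}
For $M\ge1$ let $F_M$ be the set of points $q'$ such that
\begin{equation}\label{FM}
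|\langle R^a{}_{bcd},\varphi\rangle|\le M\ell^5\,\|\partial\varphi\|_\infty
\end{equation}
for all $\ell\le1/M$ and all Lipschitz test functions $\varphi$ with compact support in $B(q',\ell)$. This says that smooth averages of the curvature around $q'$ are bounded at all small scales. The sets $F_M$ are closed.

A $C^{1,1}$ change of coordinates multiplies test functions by Lipschitz factors, and $\|\varphi\|_\infty\le\ell\|\partial\varphi\|_\infty$. So locally it maps $F_M$ into some $F_{M'}$. In locally inertial coordinates at $q'$, the bound \eqref{FM} follows from one integration by parts. Thus every point which admits locally inertial coordinates lies in some $F_M$.

\begin{Prop}\label{Prop_geo}
Let $q=0$, assume the coordinates are locally inertial at $q$ with $g(0)=\eta$, and let $E$ be the $(t,z)$-plane. Assume that, for some $M$, every point of $E$ has distance $o(1)$ from $\lambda^{-1}F_M$ as $\lambda\to0$. Put $X=\partial_t+\partial_z$. If $\Ric(X,X)(\lambda\,\cdot)$ converges in distributions to a bounded function $\kappa\mu(\theta)$, then $Q=\int_0^{2\pi}\mu e^{2i\theta}d\theta$ is zero.
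\end{Prop}

\begin{proof}
Since $|\partial g|\le C|x|$, the tensors $\lambda^{-2}(g(\lambda\,\cdot)-\eta)$ are locally bounded in $W^{1,\infty}$. Along a subsequence they converge to a limit. The nonlinear terms in $\Riem(\lambda\,\cdot)$ tend to zero in distributions, so $\Riem(\lambda\,\cdot)$ converges to the linearized curvature $\mathcal R$ of that limit. Hence $\mathcal R$ has the algebraic symmetries of a curvature tensor, it satisfies the linear Bianchi identity
\begin{equation}\label{Bianchi}
\partial_e\mathcal R_{abcd}+\partial_c\mathcal R_{abde}+\partial_d\mathcal R_{abec}=0,
\end{equation}
and its Ricci contraction takes the value $\kappa\mu(\theta)$ on $(X,X)$. The estimate \eqref{FM} is invariant under this scaling. By the assumption on $F_M$, it holds for $\mathcal R$ at every center $q'\in E$ and for all $\ell>0$.

Now average the translates of $\mathcal R$ over the square $[-L,L]^2\subset E$. The averages obey the same estimate, so a subsequence converges as $L\to\infty$. A fixed translation along $E$ changes the average by $O(1/L)$ on each test function. So the limit is independent of $t$ and $z$, and it retains all the properties above. We call it $\mathcal R$ again.

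Set $H_{ij}=\mathcal R(\partial_i,X,\partial_j,X)$ for $i,j\in\{x,y\}$. This is a symmetric matrix of distributions on $\R^2$. Since derivatives along $X$ vanish, \eqref{Bianchi} gives $\partial_kH_{ij}=\partial_jH_{ik}$. Hence $H=\partial^2\Phi$ for a distribution $\Phi$. In the Ricci contraction, the terms $-\mathcal R(\partial_t,X,\partial_t,X)$ and $\mathcal R(\partial_z,X,\partial_z,X)$ cancel. Therefore
\[
\Delta\Phi=\kappa\mu(\theta).
\]
The function $\mu-\frac1\pi\re(\overline Qe^{2i\theta})$ has no second Fourier mode, so it equals $c''+4c$ for a periodic function $c\in W^{2,\infty}$. With $\zeta=x+iy$ we have $\Delta(\zeta^2\log r)=4e^{2i\theta}$. It follows that
\[
\Phi=\frac\kappa{4\pi}\re(\overline Q\zeta^2)\log r+\kappa r^2c(\theta)+\Phi_0,
\]
where $\Phi_0$ is harmonic on $\R^2$ and hence smooth. For $\varphi\in C_c^\infty(\R^2)$ with $\int\varphi=1$ we conclude that
\[
\langle H(\ell\,\cdot),\varphi\rangle=\frac{\kappa\log\ell}{4\pi}\,\partial^2\re(\overline Q\zeta^2)+O(1)\qquad\text{as }\ell\to0 .
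\]
By \eqref{FM} the left hand side is bounded. So $Q=0$.
\end{proof}

\subsection{Conclusion of the proof}
Let $q$ be a regular oblique shock interaction, and use the frame in which the limit flow has $u^z=0$. Since $X$ is null for $\eta$, equation \eqref{Einstein} gives $\Ric(X,X)(\lambda\,\cdot)\to\kappa\mu(\theta)$. If there are locally inertial coordinates at $q$, we normalize them by a linear map so that the transition has the identity as its Jacobian at $q$. The limit flow is then unchanged.

(i) Suppose the Weyl tensor is bounded near $q$. By \eqref{Einstein} the full curvature is then bounded. Theorem \ref{Thm_C11} (i) provides locally inertial coordinates at $q$, and some $F_M$ contains a neighborhood of $q$. Proposition \ref{Prop_geo} gives $Q=0$, which contradicts Proposition \ref{Prop_Q}.

(ii) Let $\Sigma$ be an interaction surface. The points of $F_M\cap\Sigma$ which are not density points of this set in $\Sigma$ form a null set. Let $N$ be the union of these null sets over all integers $M$. Suppose $q\in\Sigma\setminus N$ admits locally inertial coordinates. Then $q$ is a density point of some $F_M\cap\Sigma$, and this remains true in the locally inertial chart, with a larger $M$. The edge plane is tangent to $\Sigma$, so the hypothesis of Proposition \ref{Prop_geo} on $F_M$ holds. We reach the same contradiction. This proves Theorem \ref{Thm_sing}. \hfill$\Box$

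\section{Existence theory for crossing shocks - Proof of Theorem \ref{Thm_exist}}\label{Sec_exist}

We perturb a crossing of shocks in Minkowski space. The shocks are kept on fixed rays, and the flow is solved sector by sector in the upstream direction, so no free boundary appears. The metric is then found by Schauder's fixed point theorem. In this section $D$ is the closed unit disc in the $(x,y)$-plane, the indices $0,1,2,3$ refer to $t,x,y,z$, and $i,j\in\{1,2\}$.

\subsection{The equations}
We look for a metric
\[
g=-e^{2\nu}(dt+A_1dx+A_2dy)^2+e^{2\omega}(dx^2+dy^2)+e^{2\psi}dz^2
\]
whose coefficients depend on $(x,y)$. Tensor components refer to the orthonormal coframe
\[
e^\nu(dt+A_1dx+A_2dy),\qquad e^\omega dx,\qquad e^\omega dy,\qquad e^\psi dz .
\]
As unknowns we take $h=(\alpha,\beta,w,f)$, where
\[
\alpha=\omega+\psi,\qquad\beta=\omega+\nu,\qquad w=\nu+\psi,\qquad f=e^{\nu-\omega}(\partial_1A_2-\partial_2A_1),
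\]
and we set $b=(\nabla\alpha,\nabla\beta,\nabla w,f)$.

The structure functions of the coframe are $e^{-\omega}$ times constant linear combinations of the entries of $b$, and hence so are the connection coefficients. On functions of $(x,y)$ the dual frame acts as $0,e^{-\omega}\partial_1,e^{-\omega}\partial_2,0$. Therefore $e^{2\omega}R_{abcd}$ is a linear form in $\nabla b$ plus a quadratic form in $b$, both with constant coefficients. The linear form is the linearized curvature. Up to symmetries, its nonzero components are
\begin{equation}\label{linR}
\begin{aligned}
\mathcal R_{0i0j}&=\partial_i\partial_j\nu,&\qquad \mathcal R_{3i3j}&=-\partial_i\partial_j\psi,\\
\mathcal R_{1212}&=-\Delta\omega,&\mathcal R_{0i12}&=-\tfrac12\partial_if .
\end{aligned}
\end{equation}
Contracting, we find $e^{2\omega}G=\mathcal Lh+\mathcal Q(b)$, where $\mathcal Q$ is quadratic and
\begin{equation}\label{L}
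\begin{gathered}
(\mathcal Lh)^{00}=-\Delta\alpha,\qquad(\mathcal Lh)^{33}=\Delta\beta,\qquad(\mathcal Lh)^{ij}=\delta_{ij}\Delta w-\partial_i\partial_jw,\\
(\mathcal Lh)^{01}=\tfrac12\partial_2f,\qquad(\mathcal Lh)^{02}=-\tfrac12\partial_1f .
\end{gathered}
\end{equation}
We take $u^3=0$. The components $G^{a3}$ and $T^{a3}$ with $a\ne3$ then vanish by the symmetry $z\to-z$.

In the same way, for a symmetric tensor $E$ depending on $(x,y)$, the equation ${\rm Div}(e^{-2\omega}E)=0$ has the form
\begin{equation}\label{div}
\partial_iE^{ia}=\mathcal B^a(b,E),
\end{equation}
with a constant bilinear form $\mathcal B$. For $E=e^{2\omega}T$ these are the Euler equations. In the unknown $U=(\rho,\mathbf u)$, $\mathbf u=(u^1,u^2)$, they read
\begin{equation}\label{Euler}
\partial_x\mathsf F^1(U)+\partial_y\mathsf F^2(U)=\mathsf B(U)\,b,\qquad\mathsf F^i=(T^{i0},T^{i1},T^{i2}),
\end{equation}
with a smooth matrix $\mathsf B$. The fluxes are exactly those of Minkowski space, and so are the Rankine-Hugoniot conditions.

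We will solve $G=\eps^2T$ for a small $\eps>0$. Multiplying $\rho$ and $p$ by $\eps^2/\kappa$ then gives $G=\kappa T$.

\subsection{The crossing in Minkowski space}
For a unit vector $n$ in the plane, let $u_n$ and $u_\tau$ be the normal and tangential components of $\mathbf u$. Define $V$ and $\chi$ by
\[
u_n=\frac V{\sqrt{1-V^2}},\qquad(u^0,u_\tau)=\frac{(\cosh\chi,\sinh\chi)}{\sqrt{1-V^2}} .
\]
The flux $n_i\mathsf F^i$ has time, tangential and normal components $m\cosh\chi$, $m\sinh\chi$ and $\Pi$, where
\[
m=\frac{(1+\sigma^2)\rho V}{1-V^2},\qquad\Pi=\frac{\rho\,(V^2+\sigma^2)}{1-V^2}.
\]
The ratio $\Pi/m$ is a constant multiple of $V+\sigma^2/V$. This has two consequences.

First, the differential of $n_i\mathsf F^i$ is singular exactly when $V\in\{0,\pm\sigma\}$. Equivalently $u_n\in\{0,\pm c_*\}$, where $c_*=\sigma/\sqrt{1-\sigma^2}$. So if $u^1>c_*$, then \eqref{Euler} is strictly hyperbolic with $x$ as time, and it has three characteristic slopes $\lambda_k$. The unit vectors with $u_n>c_*$ form an arc which contains $(1,0)$ and no characteristic normal. By continuity,
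\begin{equation}\label{spacelike}
n\cdot(1,\lambda_k)>0\quad\text{for }k=1,2,3,\qquad\text{if }u_n>c_* .
\end{equation}

Secondly, let $\Psi_n$ be the map of states which replaces $V$ by $\sigma^2/V$ and keeps $m$ and $\chi$. It is smooth for $\sigma^2<V<1$, and it preserves $n_i\mathsf F^i$. If $\sigma^2<V<\sigma$, then $\Psi_n(U)$ has supersonic normal velocity and lower pressure. It is thus the upstream state of a Lax shock with normal $n$ and downstream state $U$. The map $\Psi_n$ changes the velocity $\mathbf u/u^0$ by $\delta n$, where $\delta=(\sigma^2/V-V)/\cosh\chi$.

Let $\bar U_3$ be the state with $\rho=1$ and $\mathbf u=(2c_*,0)$. For angles $a,a'$ near $\pi/6$ put
\[
n=(\sin a,-\cos a),\quad n'=(\sin a',\cos a'),\quad\bar U_1=\Psi_n(\bar U_3),\quad\bar U_0=\Psi_{n'}(\bar U_1).
\]
The $y$-velocity of $\bar U_0$ is $\delta'\cos a'-\delta\cos a$. At $a=a'=\pi/6$ we have $\delta=\delta'=0$ and $\partial\delta'/\partial a'\neq0$. By the implicit function theorem, for $a$ slightly below $\pi/6$ there is $a'$ near $\pi/6$ for which this velocity vanishes. Then $\delta>0$, and hence $\delta'>0$.

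Fix such angles, so close to $\pi/6$ that $u^1>c_*$ in all these states and $\cot a,\cot a'<2$. Let $\bar U_2$ be the mirror image of $\bar U_1$ in the $x$-axis. Place $\bar U_3,\bar U_1,\bar U_0,\bar U_2$ in the sectors
\[
|\theta|<a,\qquad a<\theta<\pi-a',\qquad|\theta-\pi|<a',\qquad\pi+a'<\theta<2\pi-a .
\]
This flow has four Lax shocks, and it satisfies (a) - (c) of Definition \ref{Def_int}. All constants below may depend on it, but not on $\eps$.

\subsection{The flow on a given metric}
Let $\mathcal K$ be the set of $h\in C^1(D)^3\times C^0(D)$ such that $\alpha,\beta,w$ vanish at the origin, $b\in W^{1,2}$, and
\begin{equation}\label{K}
|b|\le\eps,\qquad|\nabla b|\le\eps\,r^{-1/2}.
\end{equation}
Integration along segments gives $\|b\|_{C^{1/2}}\le C\eps$. So $\mathcal K$ is convex and compact. We extend $b$ to the plane so that it is constant along rays outside $D$, which preserves \eqref{K}. The following lemma is proven in Appendix \ref{App_hyp}.

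\begin{Lemma}\label{Lem_hyp}
Let $\bar U$ be a state with $\rho>0$ and $u^1>c_*$. Let $\gamma:\R\to[-2,2]$ be Lipschitz with $1-\gamma'\lambda_k(\bar U)\ge c>0$ for all $k$. Assume that $b$ satisfies \eqref{K} and that $\|\varphi-\bar U\|_{W^{1,\infty}(\R)}\le C_0\eps$. If $\eps$ is small, then \eqref{Euler} has a unique solution on $\{|x-\gamma(y)|\le4\}$ with
\[
U(\gamma(y),y)=\varphi(y),\qquad\|U-\bar U\|_{W^{1,\infty}}\le C\eps .
\]
It depends continuously on $(\varphi,b)$ with respect to locally uniform convergence.
\end{Lemma}

Given $h\in\mathcal K$, we apply the lemma four times. Each solution is defined at least on the strip $|x|\le2$.
\begin{itemize}
\item $U_3$ has the constant data $\bar U_3$ on $x=0$.
\item $U_1$ has the data $\Psi_n(U_3)$ on the segment $x=y\cot a$, $0\le y\le1$.
\item $U_2$ is defined in the same way on the mirror image of this segment, using the mirror image of $n$.
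\item $U_0$ has data on the corner $x=-|y|\cot a'$, $|y|\le1$. They equal $\Psi_{n'}(U_1)$ for $y\ge0$. For $y\le0$ they are obtained from $U_2$ using the mirror image of $n'$.
\end{itemize}
In the last three cases $\gamma$ and $\varphi$ are continued as constants beyond the given range of $y$. The hypothesis on $\gamma$ follows from \eqref{spacelike}, because each of these states lies upstream of the shocks which carry its data. Since $U_3(0)=\bar U_3$, we have $U_1(0)=\bar U_1$ and $U_2(0)=\bar U_2$. So the two halves of the data for $U_0$ both equal $\bar U_0$ at the corner, and these data are Lipschitz.

Let $U=U[h]$ be equal to $U_k$ in the sector of $\bar U_k$. It satisfies the Rankine-Hugoniot conditions on the four rays. Being bounded, it solves \eqref{Euler} in distributions on the whole disc, origin included. For small $\eps$ its four discontinuities are Lax shocks. Its limits at the origin are exactly the states $\bar U_k$.

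\subsection{The metric for a given flow}
Let $\mathcal P$ be the space of functions on $D$ which are $C^{1/2}$ on each of the four closed sectors. For $F\in\mathcal P$ let $F_0(\theta)$ be the radial limit at the origin, and set
\[
\mathsf M(F)=\int_0^{2\pi}F_0(\theta)\begin{pmatrix}\cos2\theta&\sin2\theta\\ \sin2\theta&-\cos2\theta\end{pmatrix}d\theta .
\]
Extend $F$ constantly along rays outside $D$, and multiply it by a radial cutoff which equals $1$ on $D$ and vanishes for $r\ge2$. Let $\mathcal NF$ be the convolution of this extension with $\frac1{2\pi}\log r$. In Section \ref{Sec_prelim}, choose a disc $B\subset D$ whose closure misses the four lines which contain the shocks. The next lemma is proven in Appendix \ref{App_pot}.

\begin{Lemma}\label{Lem_pot}
For $F\in\mathcal P$ we have on $D$
\[
|\nabla\mathcal NF|+\Big|\partial^2\mathcal NF-\frac{\log r}{2\pi}\,\mathsf M(F)\Big|+\mathcal DF\le C\|F\|_{\mathcal P}.
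\]
\end{Lemma}

For $h\in\mathcal K$ put
\[
F=\eps^2e^{2\omega}\,T(U[h])-\mathcal Q(b).
\]
Then $\|F\|_{\mathcal P}\le C\eps^2$, and the Einstein equations are $\mathcal Lh=F$. Guided by \eqref{L}, set
\[
H=\begin{pmatrix}F^{22}&-F^{12}\\-F^{12}&F^{11}\end{pmatrix},\qquad\xi=-2F^{02}dx+2F^{01}dy,
\]
and define $h'=(\alpha',\beta',w',f')$ by
\[
\alpha'=-\mathcal NF^{00},\qquad\beta'=\mathcal NF^{33},\qquad w'=K_2H,\qquad f'=K_1\xi,
\]
subtracting from the first three functions their values at the origin. Lemmas \ref{Lem_type} and \ref{Lem_pot} give
\begin{equation}\label{bounds}
|b'|+|\partial^2w'|+|\nabla f'|\le C\eps^2,\qquad|\partial^2\alpha'|+|\partial^2\beta'|\le C\eps^2(1+|\log r|).
\end{equation}
So $h'\in\mathcal K$ for small $\eps$.

The map $h\mapsto h'$ is continuous. Indeed, if $h_l\to h$ in $\mathcal K$, then the corresponding tensors $F$ converge uniformly by Lemma \ref{Lem_hyp}. Hence $h_l'\to h'$ uniformly, and so in $\mathcal K$ by compactness. By Schauder's theorem there is a fixed point $h=h'$.

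\subsection{Recovering the full Einstein equations}
At the fixed point let
\[
E=\mathcal Lh-F=\big(\mathcal Lh+\mathcal Q(b)\big)-\eps^2e^{2\omega}T .
\]
By construction $E^{00}=E^{33}=0$, and the other components are bounded by \eqref{bounds}. We claim that $E=0$.

For smooth $h$, the tensor $\mathcal Lh+\mathcal Q(b)$ satisfies \eqref{div} by the contracted Bianchi identity. Mollification extends this to $b\in C^0\cap W^{1,2}$. The tensor $e^{2\omega}T$ satisfies \eqref{div} by the Euler equations. Hence so does $E$, and
\[
\|\partial_iE^{ia}\|_\infty\le C\eps\|E\|_\infty,\qquad a=0,1,2 .
\]
By \eqref{L},
\[
\partial^2w-H=\begin{pmatrix}E^{22}&-E^{12}\\-E^{12}&E^{11}\end{pmatrix},\qquad df-\xi=-2E^{02}dx+2E^{01}dy .
\]
So the components of $\curl H$ and $d\xi$ are constant multiples of the $\partial_iE^{ia}$. On the other hand, Lemma \ref{Lem_homotopy} gives $\partial^2w-H=P_2\curl H$ and $df-\xi=P_1d\xi$. Together these show $\|E\|_\infty\le C\eps\|E\|_\infty$. Thus $E=0$ for small $\eps$.

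It remains to recover $A$ from $f$. Let $\chi_0$ be a smooth cutoff, supported in $r<1$ and equal to $1$ for $r\le\frac12$. Set $k=\chi_0e^{\omega-\nu}f$ and
\[
A_1=-\mathcal N\partial_2k,\qquad A_2=\mathcal N\partial_1k,
\]
subtracting constants so that $A(0)=0$. Then $\partial_1A_2-\partial_2A_1=k$. Since $df=\xi$, we have $\nabla k\in\mathcal P$. Lemma \ref{Lem_pot} gives $|\partial^2A|\le C(1+|\log r|)$.

We have obtained a solution of $G=\eps^2T$ on $r<\frac12$ with $g=\eta$ on $\Sigma$. It has the properties (i) and (ii) of Theorem \ref{Thm_exist}.

\subsection{The Kretschmann scalar}
Up to a constant,
\[
\nu-\psi=\beta-\alpha=\mathcal N(F^{00}+F^{33}).
\]
The term $\mathcal Q(b)$ is continuous, so it does not contribute to $\mathsf M$. Also $T^{00}+T^{33}=(\rho+p)(u^0)^2$. Since $\partial^2(\nu+\psi)=\partial^2w$ is bounded, Lemma \ref{Lem_pot} gives
\[
\partial^2\nu=\frac{\eps^2\log r}{4\pi}\,\mathsf M(\mu)+O(1),\qquad\partial^2\psi=-\frac{\eps^2\log r}{4\pi}\,\mathsf M(\mu)+O(1).
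\]
The squares of the entries of $\mathsf M(\mu)$ sum to $2|Q|^2$. The functions $\Delta\omega$, $\nabla f$ and $b$ are bounded, and $\omega=O(r)$. By \eqref{linR},
\begin{align*}
R_{abcd}R^{abcd}&=4|\partial^2\nu|^2+4|\partial^2\psi|^2+O(|\log r|)\\
&=\frac{\eps^4|Q|^2}{\pi^2}(\log r)^2+O(|\log r|).
\end{align*}
After the rescaling of $\rho$ and $p$ this is \eqref{Kretschmann}, and $Q\neq0$ by Proposition \ref{Prop_Q}. Finally, the translations in $t$ and $z$ are isometries which act transitively on $\Sigma$. So the conclusion of Theorem \ref{Thm_sing} (ii) holds at every point of $\Sigma$. This proves Theorem \ref{Thm_exist}. \hfill$\Box$

\appendix

\section{Hyperbolic estimates - Proof of Lemma \ref{Lem_hyp}}\label{App_hyp}

Near $\bar U$, write \eqref{Euler} as $U_x+\mathsf A(U)U_y=\mathsf S(U)b$, and let $l_k(U)$ be smooth left eigenvectors of $\mathsf A$. Mollify $\gamma$, $\varphi$ and $b$. This preserves the hypotheses on $\gamma$ and $\varphi$ and the bound $|b|\le\eps$. Since $r^{-1/2}\le|x|^{-1/2}$, we also have, uniformly in the mollification,
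\begin{equation}\label{intb}
\int_{-6}^6\sup_y|\nabla b(x,y)|\,dx\le C\eps .
\end{equation}
With $x'=x-\gamma(y)$ as time, the system is strictly hyperbolic, with speeds $\lambda_k/(1-\gamma'\lambda_k)$ and smooth bounded coefficients. By the classical theory in one space variable \cite{LiYu}, it has a smooth local solution in both directions of $x'$. This solution continues as long as $U$ stays near $\bar U$ and $\nabla U$ stays bounded.

Put $w_k=l_k(U)U_y$. On the initial curve
\[
\varphi'=(I-\gamma'\mathsf A)U_y+\gamma'\mathsf Sb,
\]
so $|w_k|\le C\eps$ there. Differentiating the system in $y$ gives
\[
|(\partial_x+\lambda_k\partial_y)w_k|\le C\big(|U_y|^2+\eps|U_y|+|\nabla b|\big).
\]
Along characteristics, $dx'/dx=1-\gamma'\lambda_k$ lies between two positive constants. Let $N$ be the supremum of $|U_y|$ up to some value of $|x'|\le4$. Integrating along characteristics and using \eqref{intb}, we find
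\[
N\le C(\eps+\eps N+N^2).
\]
The system itself gives $|U_x|+|U-\bar U|\le C(N+\eps)$. For small $\eps$, a continuity argument shows that the solution exists for $|x'|\le4$, with $\|U-\bar U\|_{W^{1,\infty}}\le C\eps$. The Arzel\`a-Ascoli theorem removes the mollification.

Let $U$ and $\tilde U$ be two such Lipschitz solutions, and put $Z_k=l_k(U)(U-\tilde U)$. Then
\[
|(\partial_x+\lambda_k(U)\partial_y)Z_k|\le C|U-\tilde U|
\]
almost everywhere, and hence along almost every characteristic. Gronwall's inequality in $x'$ gives $U=\tilde U$. Continuous dependence follows from uniqueness and compactness. \hfill$\Box$

\section{Potential estimates - Proof of Lemma \ref{Lem_pot}}\label{App_pot}

Normalize $\|F\|_{\mathcal P}=1$, and let $x\in D$ now denote a point off the four rays, with $|x|=r$. The bound on $\nabla\mathcal NF$ is clear. We have
\[
\partial^2\mathcal NF(x)=\tfrac12F(x)I+{\rm p.v.}\!\int\mathsf k(x-x')F(x')\,dx',
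\]
where the kernel, in polar coordinates, is
\[
\mathsf k=-\frac1{2\pi r^2}\begin{pmatrix}\cos2\theta&\sin2\theta\\ \sin2\theta&-\cos2\theta\end{pmatrix}.
\]
Fix $c>0$ so small that the disc $B(x,cr)$ always misses the origin and meets at most one ray. We split the integral into three parts.

Consider first $B(x,cr)$. On the side of the ray which contains $x$, replace $F$ by $F(x)$. On the other side, if there is one, replace $F$ by its one-sided value at the point of the ray closest to $x$. This changes $F(x')$ by at most $C|x-x'|^{1/2}$, so it changes the integral by a bounded amount. The kernel has integral zero over every half circle centered at $x$. Let $d$ be the distance from $x$ to the ray. Circles of radius $s<d$ contribute nothing. A circle of radius $s>d$ is cut into two arcs which differ from half circles by an angle $O(d/s)$. The total is at most $C\int_d^\infty d\,s^{-2}ds=C$.

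The region where $|x'-x|>cr$ and $|x'|<2r$ contributes a bounded amount, by the size of the kernel.

On $2r<|x'|<2$, replace $\mathsf k(x-x')$ by $\mathsf k(x')$ and $F$ by $F_0$. The errors in the integrand are $O(r|x'|^{-3})$ and $O(|x'|^{-3/2})$, and their integrals are bounded. What remains is exactly $\frac{\log r}{2\pi}\mathsf M(F)$.

Finally we estimate $\mathcal DF(x)$, for any $x\in D$. Let $\varphi$ be a linear function which vanishes on one of the four lines and satisfies $0<c_1\le\varphi\le c_2$ on $B$. The disc $(1-s)x+sB$ meets this line only if
\[
\frac{|\varphi(x)|}{c_2}\le\frac s{1-s}\le\frac{|\varphi(x)|}{c_1}.
\]
This set has measure at most $\log(c_2/c_1)$ for $ds/s$. If the disc meets none of the lines, the oscillation of $F$ on it is at most $Cs^{1/2}$. Hence $\mathcal DF\le C$. \hfill$\Box$

\end{document}
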